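\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ls}{\mathsf{s}}
\newcommand{\lu}{\mathsf{u}}
\newcommand{\lm}{\mathsf{t}}
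\DeclareMathOperator{\slope}{sl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\setcounter{tocdepth}{1}

\title[A limit law for $p$-adic slopes]{A limit law for the $p$-adic slopes of cuspidal representations over function fields and some applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective curve of genus $g\geq 2$ over $\FF_q$, with $q=p^m$. The $p$-adic valuations of the Hecke eigenvalues of an everywhere unramified cuspidal representation of $GL_2$ are governed by its generic slope, a number in $[0,1]$. We determine the distribution of this number for almost all $X$, when $m$ is large and $p$ is large compared with $m$. It is a binomial law with mean $1-2^{g-1}\zeta(2g-2)/\pi^{2g-2}$.

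As applications, we obtain a central limit theorem for the slopes, and we show that every rational number in $(0,1]$ is a slope.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Dr}, Drinfeld used the trace formula to count the everywhere unramified cuspidal representations of $GL_2$ over the function field of a curve $X/\FF_q$ of genus $g\geq2$. His answer looks like a Lefschetz fixed point formula, with main term $q^{4g-3}$. By means of Arthur's truncated traces, Yu extended the count to $GL_n$ \cite{Yu1} and related similar counts for other reductive groups to Hitchin's moduli spaces \cite{Yu2,Yu3}. Deligne \cite{De} suggested a $p$-adic explanation: the representations should be the fixed points of Frobenius pull-back on a moduli space of connections. Abe and Yu \cite{AY} have recently proved a fixed point formula of this kind.

These results give the number of fixed points. They do not say where the fixed points lie, and so they leave their $p$-adic invariants undetermined. In this article we locate almost all of them in rank two, and we deduce the distribution of their slopes.

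Let $q=p^m$. Let $\cA(X)$ be the set of everywhere unramified cuspidal representations of $GL_2$ that stay cuspidal over all constant field extensions, taken up to twist by characters of the degree. Fix an isomorphism $\mathbb{C}\cong\overline{\mathbb{Q}}_p$, and let $v$ be the valuation with $v(p)=1$. Suppose that $\Pi\in\cA(X)$ has Satake parameters $\alpha_x,\beta_x$ at a place $x$ with residue field of order $q_x$. The number
\[ \slope(\Pi)=|v(\alpha_x/\beta_x)|\,/\,v(q_x) \]
is the same for all but finitely many $x$, and it lies in $[0,1]$ (\cite{La}, \cite[Theorem 1.3.3]{DK}). We call it the \emph{slope} of $\Pi$. It is the gap in the generic Newton polygon of the associated $F$-isocrystal. Put
\[ \mu_g=\frac{2^{g-1}\zeta(2g-2)}{\pi^{2g-2}},\qquad\text{so that}\quad \mu_2=\frac13,\quad \mu_3=\frac2{45},\quad \mu_4=\frac8{945}. \]

\begin{theorem}\label{Main}
Let $g\geq2$. There are constants $C,c>0$, depending only on $g$, with the following property. For every $q=p^m$, all but a proportion $Cq^{-1/2}$ of the curves $X$ of genus $g$ over $\FF_q$ satisfy, for every subset $I\subseteq[0,1]$,
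\[ \Bigg|\,\frac{\#\{\Pi\in\cA(X)\mid \slope(\Pi)\in I\}}{\#\cA(X)}-\sum_{i/m\in I}\binom{m}{i}(1-\mu_g)^i\mu_g^{m-i}\Bigg|\leq C\Big(\frac mp+e^{-c\sqrt m}\Big). \]
\end{theorem}

Here curves are counted with weight $1/|\mathrm{Aut}(X)|$. In genus $2$, for example, almost all cuspidal representations have slope close to $2/3$ when $1\ll m\ll p$.

The binomial law arises as follows. The $q$-Frobenius is a composite of $m$ steps. Modulo $p$, each step passes through a component of the nilpotent cone in Hitchin's moduli space. A step through the component of stable bundles contributes $0$ to $m\cdot\slope(\Pi)$, and any other step contributes $1$. The main point is that the stable component occurs with probability $\mu_g+O(1/p)$, whatever the later steps are. We prove this on a Mumford curve, where the equations expressing nilpotence of the $p$-curvature decouple along the edges of the skeleton. We then assemble periodic orbits from short excursions that begin and end at the uniformizing Higgs bundle, and we lift them to $F$-isocrystals. This produces $(1-o(1))q^{4g-3}$ representations of known slope. The trace formula shows that they are almost all there are.

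\begin{remark}
Several ingredients come from earlier work. Mochizuki \cite{Mo1,Mo2} counted opers with nilpotent $p$-curvature, lifted the ordinary ones to $F$-crystals, and introduced the use of totally degenerate curves for such counts. Our periodic orbits are close relatives of the periodic and twisted periodic Higgs--de Rham flows of \cite{LSZ2,SYZ}. Yang and Zuo \cite{YZ} compared such flows with an automorphic count on $\mathbb{P}^1$ minus four points. Our slices are de Rham analogues of the very stable upward flows of Hausel and Hitchin \cite{HH}. The argument that deduces nondegeneracy of fixed points from purity is in \cite{AY}.

The constant $\mu_g$ is also known in other roles. It is the volume of a polytope that computes Witten's volume of the moduli space of stable bundles \cite{Wi,JW}. Lattice points in dilates of this polytope count dormant opers \cite{Mo2,LO,Wa}. Finally, $\mu_gp^{3g-3}$ is the leading term of the degree of the Verschiebung on stable bundles \cite{KW,Zh}. We do not use these formulas, but they agree with Theorem \ref{mumford}. As far as we know, no limit law for the slopes was previously available.
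\end{remark}

\begin{remark}
Theorem \ref{Main} has content only when $m$ is large and $m/p$ is small. We do not prove a limit law for fixed $p$, for every individual curve, or in higher rank.
\end{remark}

\subsection{Some applications}
If $\Pi$ is twisted so that its central character has finite order, its Hecke eigenvalue at $x$ is $a_x=q_x^{1/2}(\alpha_x+\beta_x)$.

\begin{coro}\label{clt}
Let $m\to\infty$ and $m/p\to0$, and let $X$ run through curves that are not exceptional in Theorem \ref{Main}. For $\Pi$ chosen uniformly in $\cA(X)$, the variable
\[ \sqrt{\frac{m}{\mu_g(1-\mu_g)}}\;\big(\slope(\Pi)-1+\mu_g\big) \]
converges in law to a standard Gaussian. In particular the ordinary representations, those of slope $1$, have density zero. For each $\epsilon>0$, a proportion tending to $1$ of the $\Pi$ satisfy $|v(a_x)/v(q_x)-\mu_g/2|<\epsilon$ for all but finitely many $x$.
\end{coro}

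The second application needs no relation between $m$ and $p$. It shows that the bound $\slope(\Pi)\leq1$ is the only constraint on a non-zero rational slope.

\begin{coro}\label{exist}
Let $p$ be large in terms of $g$, and let $R\geq1$. There is a dense open substack $U$ of the moduli stack of curves of genus $g$ over $\FF_p$ with the following property. For every $m$, every $X\in U(\FF_{p^m})$ and every integer $i$ with $m/R\leq i\leq m$, some $\Pi\in\cA(X)$ has slope $i/m$.
\end{coro}

\subsection{Structure of the article}
Section \ref{notation} fixes notations and lists the results we quote. Section \ref{slices} studies one step of Frobenius descent in characteristic $p$. In Section \ref{statements} we state the three theorems from which everything follows. The first is proved in Section \ref{proofmumford}, after the preparations of Section \ref{metrics}. The other two are proved in Section \ref{proofrest}. Section \ref{appl} deduces Theorem \ref{Main} and the applications.

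\section{Notations}\label{notation}

\subsection{Curves and connections}
We fix $g\geq2$ and put $d=3g-3$ and $\mu=\mu_g$. The constants $C,c$ and all implied constants depend only on $g$. We assume $p>C$, since Theorem \ref{Main} is empty otherwise.

A curve is smooth, projective and geometrically connected of genus $g$. Its canonical bundle is $\Omega$ and its Jacobian is $J$. Over an algebraically closed field $k$ of characteristic $p$, we write $F:X\to X'=X^{(p)}$ for the relative Frobenius.

A \emph{bundle} is a vector bundle of rank two with trivialized determinant. A \emph{connection} is a bundle $E$ with a connection $\nabla$ for which the trivialization is horizontal. It is \emph{stable} if its horizontal line subbundles have negative degree. A non-zero horizontal map between stable connections is an isomorphism. Higgs fields are traceless.

Let $\psi$ be the $p$-curvature of $E$. Then $\det\psi$ is the pull-back of a quadratic differential
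\[ h(E)\in H^0(X',\Omega^2)\cong k^d. \]
Let $\partial$ be a vector field with $\partial^p=b\,\partial$, and let $A$ be the matrix of $\nabla_\partial$. Then
\begin{equation}\label{lead}
\psi(\partial)=A^p-bA+(\text{a universal polynomial of degree $<p$ in }A,\partial A,\partial^2A,\dots).
\end{equation}

\subsection{The inverse Cartier transform}\label{cartier}
A lift of $X'$ to $W_2(k)$ determines an equivalence $C^{-1}$ from Higgs bundles $(H,\theta)$ on $X'$ with $\det\theta=0$ to connections on $X$ with $h=0$ \cite[Theorem 2.8]{OV}. It is $k$-linear, so it applies to families over Artinian $k$-algebras.

We use the description of \cite{LSZ1}. Where $F$ has a lift $\phi$, the connection is $F^*H$ with $\nabla=\nabla^{\rm can}+\frac{d\phi}{p}F^*\theta$. Two lifts are compared by $1+\frac{\phi_1-\phi_2}{p}F^*\theta$. The $p$-curvature is $F^*\theta$ up to sign.

\subsection{Isocrystals and cuspidal representations}\label{facts}
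Choose lifts of $X$ and $X'$ to $W(k)$. Over a flat $p$-adically complete $W(k)$-algebra, a connection has a pull-back $F^*$. It is defined by local lifts of $F$, glued by Taylor's formula.

If $X$ is defined over $\FF_q$, then $F^m$ is its Frobenius endomorphism. Let $\cE$ be a vector bundle with connection over the integers of a finite extension of $\mathbb{Q}_p$. If $F^{m*}\cE[1/p]\cong\cE[1/p]$, then $\cE[1/p]$ is a convergent isocrystal, by Dwork's trick. We quote three results.
\begin{enumerate}
\item[(a)] Uniformly in $X$, one has $\#\cA(X)=q^{4g-3}(1+O(q^{-1/2}))$ (\cite{Dr}, \cite[Th\'eor\`eme 1.1]{Yu1}).
\item[(b)] The set $\cA(X)$ is in bijection with the set of irreducible convergent $\overline{\mathbb{Q}}_p$-isocrystals of rank two on $X$ that are fixed by $F^{m*}$. Up to a twist, Satake parameters correspond to Frobenius eigenvalues. In rank one there are $|J(\FF_q)|$ fixed isocrystals (\cite[Theorem 4.2.2]{Ab}).
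\item[(c)] For $\cE$ of rank two as in (b), the eigenvalues of Frobenius on $H^1(X,\ad\cE)$ have absolute value $q^{1/2}$. Indeed $\ad\cE$ is pure of weight zero by \cite{Ab}, and \cite{Ke} applies.
\end{enumerate}

\subsection{Bounded families}\label{bounded}
Let $B$ be a dense affine open subscheme of the Hilbert scheme of smooth tricanonical curves over $\ZZ$. Its fibres in large characteristic are geometrically irreducible. Proportions of curves over $\FF_q$ can be computed in $B(\FF_q)$, up to an error $O(1/q)$.

A family of objects on curves is \emph{bounded} if it comes by base change from a scheme of finite type over $\ZZ$ that depends only on $g$. On finitely many affine charts, such a family is presented by matrices whose sizes and degrees are $O(1)$.

We use B\'ezout's inequality in the following form (cf.\ \cite[Example 12.3.1]{Fu}). In an affine variety of dimension $r$ and degree $O(1)$, the irreducible components of a subset defined by equations of degree at most $\Delta$ have total degree $O(\Delta^r)$.

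\section{Slices and their nilpotent points}\label{slices}
In this section $X$ is a curve over an algebraically closed field $k$ of characteristic $p$.

\subsection{Hodge data}
\begin{definition}
A \emph{Hodge datum} $f$ on $X$ is an object of one of the following two kinds. To it we attach a \emph{slice} $W_f$ and an integer $\gamma(f)$.
\begin{enumerate}
\item A \emph{stable} datum is a very stable bundle $V$, that is, a bundle with no non-zero nilpotent Higgs field. The slice is the space of connections on $V$, and $\gamma(f)=2^d$.
\item An \emph{unstable} datum is a line bundle $L$ of positive degree with a non-zero map $\beta:L\to L^{-1}\otimes\Omega$ whose divisor $D$ is reduced. The slice classifies the connections that contain $L$ as a subbundle with second fundamental form $\beta$. We put $\gamma(f)=2^n$, where $n=\deg D=2g-2-2\deg L$. The datum is \emph{maximal} if $n=0$.
\end{enumerate}
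\end{definition}

A very stable bundle is stable. In both cases a point of $W_f$ is a stable connection, and its isomorphism class determines both $f$ and the point. A line bundle of order two has a canonical connection. Twisting by such line bundles permutes the maximal data simply transitively.

\begin{prop}\label{finite}
The slice $W_f$ is an affine space of dimension $d$. The map $h:W_f\to H^0(X',\Omega^2)$ is finite and flat of degree $\gamma(f)p^d$. The same holds for a family of Hodge data over a valuation ring.
\end{prop}
\begin{proof}
In the stable case, $W_f$ is a torsor under $H^0(\ad V\otimes\Omega)$. By \eqref{lead}, the map $h$ has degree $2p$, and its leading part is $\phi\mapsto(\det\phi)^p$. This vanishes only at $0$. Hence $h$ is finite and flat of degree $(2p)^d$.

In the unstable case, choose \'etale locally a coordinate $z$ and a generator $\sigma$ of $L$, and write a prime for $\nabla_{d/dz}$. We can arrange that $\sigma\wedge\sigma'=1$ away from $D$, and that $\sigma\wedge\sigma'=z$ near a point of $D$. Then $\sigma''=Q\sigma$, respectively $\sigma''=\sigma'/z+Q\sigma$. In the second case write $\sigma'=\alpha\sigma+z\sigma_1$ and $\sigma_1'=\alpha_1\sigma-\alpha\sigma_1$ in a basis $\sigma,\sigma_1$ of $E$. One finds
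\[ Q=\alpha'-\alpha/z+\alpha^2+z\alpha_1. \]
So the functions $Q$ that occur are exactly those of the form $a/z+a^2+O(z)$, and $Q$ determines $E$.

Without the condition on the constant term, these scalar equations form a torsor under $H^0(\Omega^2(D))$. Take as coordinates the residues $a_1,\dots,a_n$ at the points $x_i$ of $D$, together with an element $\phi\in H^0(\Omega^2)$. Then $W_f$ is defined by
\[ \phi(x_i)=a_i^2+(\text{an affine function of }a_1,\dots,a_n),\qquad 1\leq i\leq n. \]
As $n\leq2g-4$, the linear forms $\phi(x_i)$ are independent. So $W_f$ is an affine space of dimension $d$. Give degree $1$ to the $a_i$ and degree $2$ to $\phi$. By \eqref{lead}, applied after rescaling $\sigma'$ by a constant, the leading part of $h$ is $-\phi^p$. The leading parts of $h$ and of the equations vanish together only at the origin. Hence $h$ is finite and flat of degree $2^np^d$.

Both arguments work over a valuation ring.
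\end{proof}

\subsection{Clean zeros}\label{clean}
A \emph{zero} of $f$ is a point $E\in W_f$ with $h(E)=0$. Let $\nu(E)$ be its multiplicity. Its \emph{mass} is $\nu(E)/\gamma(f)p^d$. By Proposition \ref{finite}, the masses of the zeros of $f$ add up to $1$.

Write $E=C^{-1}(H,\theta)$. We say that $E$ is \emph{clean} in the following two cases, and in each we define a Hodge datum $f'$ on $X'$, the \emph{antecedent} of $E$.
\begin{enumerate}
\item $\theta=0$ and $H$ is very stable. Then $f'=H$.
\item $\theta\neq0$ and $\theta$ has only simple zeros. Then $f'=(L',\beta')$, where $L'=H/\ker\theta$ and $\beta'$ is induced by $\theta$. The degree of $L'$ is positive because $E$ is stable.
\end{enumerate}
These notions can be expressed through $\psi$, so they do not depend on the lift of $X'$.

Let $\cF$ be the formal deformation space of $f'$. It is smooth, of dimension $d$ in the first case and $n'=\deg\dv\beta'$ in the second. In the first case put $\cN=\cF$. In the second, $H$ is an extension of $L'$ by $L'^{-1}$ with some class $\xi\in H^1(L'^{-2})$, and $\cN$ denotes the formal deformation space of $(L',\beta',\xi)$. Since $h^1(L'^{-2})=d-n'$, the space $\cN$ is smooth of dimension $d$ in both cases. The functor $C^{-1}$ embeds $\cN$ in the deformation space of $E$. Let $\iota(E)\leq\nu(E)$ be the length of its intersection with $W_f$.

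\begin{lemm}\label{mult}
If $E$ is clean with antecedent $f'$, then $\nu(E)\leq\gamma(f')\,\iota(E)$.
\end{lemm}
\begin{proof}
Let $\Lambda$ be the local ring of $h^{-1}(0)\subset W_f$ at $E$. The universal connection over $\Lambda$ is $C^{-1}(H_\Lambda,\theta_\Lambda)$, with $\det\theta_\Lambda=0$.

Suppose that $f'$ is stable. Write $\theta_\Lambda=\sum y_i\phi_i$ in a basis of $H^0(\ad H_\Lambda\otimes\Omega)$. The equation $\det\sum Y_i\phi_i=0$ defines a graded complete intersection of $d$ quadrics, which is free of rank $2^d$ over $\Lambda$. Hence the modules $(y)^i/(y)^{i+1}$ need at most $2^d$ generators in total. The point over $\Lambda/(y)$ lies in $\cN$, and the inequality follows.

Suppose that $f'$ is unstable. Near the $i$-th zero of $\beta'$ write $\theta_\Lambda=\left(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\right)dz$, where $b$ is a unit times $z-z_i$, and $z_i\in\Lambda$ is nilpotent. Put $y_i=a(z_i)$. From $a^2+bc=0$ we get $y_i^2=0$. Modulo all the $y_i$ we have $a=ba_1$ and $c=-ba_1^2$. Then $\ker\theta_\Lambda$ is a line subbundle, and the point lies in $\cN$. The length of $\Lambda$ is at most $2^{n'}$ times that of $\Lambda/(y)$.
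\end{proof}

\begin{lemm}\label{bezout}
A Hodge datum has $O(p^{d-1})$ zeros that have $\psi\neq0$ and are not clean.
\end{lemm}
\begin{proof}
The Higgs bundles in question are given by triples $(L',\beta',\xi)$ with $\dv\beta'$ non-reduced. The divisor determines $L'$ up to finitely many choices. So they belong to $O(1)$ bounded families $(H_y,\theta_y)_{y\in Y}$, where $Y$ is affine of dimension $(n'-1)+(d-n')=d-1$ and each isomorphism class occurs finitely often.

Fix $x\in X$ with image $x'\in X'$. We may present $H_y$ as the kernel of a matrix $\cO(Nx')^r\to\cO(N'x')^{r'}$ of constant rank. We may present $\theta_y$ and the determinant pairing by matrices that are regular outside $x'$. All sizes, pole orders and degrees in $y$ are $O(1)$.

Compute $C^{-1}$ with one lift of $F$ on $X-x$ and another near $x$. Their difference divided by $p$ is a section of $F^*\Omega^{-1}$. By Riemann--Roch we can arrange that its pole at $x$ has order $O(p)$. Let $P=V^\vee$ or $P=L^{-1}$, according to the kind of $f$. By \ref{cartier}, the sections of $C^{-1}(H_y)\otimes P$ are the solutions of a linear system in a fixed vector space of dimension $M=O(p)$. The coefficients of the system have degree $O(1)$ in $y$.

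Define $Y_1\subseteq Y$ by the vanishing of the $M\times M$ minors. If $f$ is unstable, require also that $\sigma\wedge\nabla\sigma$ be proportional to $\beta$ for each vector $\sigma$ formed by the signed maximal minors of $M-1$ rows. All these equations have degree $O(p)$.

Suppose that $C^{-1}(H_y)\in W_f$. Then the solution space at $y$ is a line, and $y\in Y_1$. The solution is an isomorphism from $V$, or a subbundle $L$ with non-zero second fundamental form. These conditions are open, so all nearby points of $Y_1$ also give zeros of $f$. There are finitely many zeros, so $y$ is isolated in $Y_1$. B\'ezout's inequality finishes the proof.
\end{proof}

\section{Statements of the main theorems}\label{statements}

\subsection{Mumford curves}
Let $K$ be an algebraic closure of $\overline{\FF}_p((t))$. Here a \emph{Mumford curve} is a curve over $K$ whose stable reduction consists of $2g-2$ projective lines, each meeting the others in three points.

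\begin{theorem}\label{mumford}
There is a class of \emph{good} Hodge data on Mumford curves, containing all unstable data, with the following property. Let $f$ be good and put $\rho=(8g)^{-d}$. Among the clean zeros of $f$,
\begin{enumerate}
\item those whose antecedent is stable and good have total mass at least $(1-C/p)\mu$;
\item those whose antecedent is unstable have total mass at least $(1-C/p)(1-\mu)$;
\item those whose antecedent is maximal have total mass at least $\rho$.
\end{enumerate}
\end{theorem}

\subsection{Excursions}
Let $X$ be a curve over an algebraically closed field, and put $X_j=X^{(p^j)}$. Fix a maximal datum $f_0$ on $X$. A \emph{chain} of length $\ell$ is a sequence
\[ (f_0,E_0,f_1,\dots,E_{\ell-1},f_\ell) \]
in which $E_j$ is a clean zero of $f_j$ with antecedent $f_{j+1}$. Its mass is the product of the masses of the $E_j$. Its \emph{word} records the kinds of $f_1,\dots,f_\ell$: we write $\ls$ for stable, $\lm$ for maximal, and $\lu$ otherwise. The chain is an \emph{excursion} if its last letter is its only letter $\lm$.

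Let $r_X(w)$ be the total mass of the excursions with word $w$. It does not depend on $f_0$. It is unchanged by Frobenius twists and by extension of the base field. If $w$ is indexed by $\ZZ/m$ and contains $\lm$, we cut it after each $\lm$ and define $r_X(w)$ as the product over the pieces. For a curve over $\FF_q$ these numbers are computed over $\overline{\FF}_p$. We write $r_{\rm gen}$ for the generic curve of characteristic $p$.

\begin{theorem}\label{special}
For every $R\geq1$ there is a closed subset $\Sigma_R\subsetneq B_{\FF_p}$ of total degree at most $p^{CR^2}$ with the following property. If $X$ corresponds to an $\overline{\FF}_p$-point outside $\Sigma_R$, then $r_X(w)\geq r_{\rm gen}(w)$ for all words of excursions of length at most $R$.
\end{theorem}

\begin{theorem}\label{lift}
For every curve $X$ over $\FF_q$ and every integer $i$,
\[ \#\{\Pi\in\cA(X)\mid\slope(\Pi)=i/m\}\ \geq\ |J(\FF_q)|\;q^d\sum_w r_X(w). \]
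The sum is over the words indexed by $\ZZ/m$ that contain $\lm$ and have exactly $m-i$ letters $\ls$.
\end{theorem}

\section{Metrics on the skeleton of a Mumford curve}\label{metrics}
In this section and the next, $X$ is a Mumford curve and $k=\overline{\FF}_p$. Each object is defined over a finite extension of $k((t))$. We put $\varepsilon=2g/p$.

\subsection{Metrics and their reductions}
The skeleton $\Gamma$ of $X$ is a trivalent graph with $2g-2$ vertices and $d$ edges. We consider only its rational points. Such a point $x$ is an absolute value on $K(X)$, and its residue field is the function field of a projective line $C_x$. The two or three branches of $\Gamma$ at $x$ are the \emph{marked points} of $C_x$. Every other point of $C_x$ corresponds to a residue disc of $X$.

A segment of an edge is the skeleton of an annulus. We choose a coordinate $z\in K(X)$ on it and put $\partial=z\,d/dz$. Then $\partial^p=\partial$, and $|\partial a|\leq|a|$ on the segment. Differential forms are normed by $|dz/z|=1$. At a marked point, the order of a form on $C_x$ is measured relative to $dz/z$. So the orders of a $1$-form add up to $0$ if $x$ is bivalent, and to $1$ if $x$ is a vertex. The map $F$ identifies $\Gamma$ with the skeleton of $X'$, where the coordinate is $z^p$.

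\begin{definition}
A \emph{metric} on a bundle $E$ is a family of norms $\|\cdot\|_x$, for $x\in\Gamma$, on its space of rational sections, subject to the following condition. The graph is a union of finitely many closed segments, each of which has a \emph{frame}. This is a rational basis $v_1,v_2$ such that, all along the segment,
\[ \|a_1v_1+a_2v_2\|=\max_i|a_i|\,\|v_i\|,\qquad \|v_1\|\,\|v_2\|=|v_1\wedge v_2|,\qquad \|v_i\|=|c_i|\,|z|^{\theta_i}, \]
with $c_i\in K^\times$ and $\theta_i\in\mathbb{Q}$.
\end{definition}

Any basis that satisfies the second equality also satisfies the first.

The reduction $\tilde E_x$ of the unit ball of $\|\cdot\|_x$ is a plane over $k(C_x)$. For a section $\sigma\neq0$ we write $\tilde\sigma$ for the reduction of a constant multiple of norm one. Each $\tau\in C_x$ defines an order function on $\tilde E_x$, as follows.
\begin{itemize}
\item If $\tau$ is marked, take $z$ with $|z|$ decreasing along this branch. Near $x$, the norm $\|\sigma\|$ is proportional to $|z|^{\ord_\tau\tilde\sigma}$.
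\item For the other points, take a semistable model whose dual graph subdivides $\Gamma$ at $x$, and remove all components except $C_x$. On the regular surface that remains, $E$ and the unit ball define a reflexive, hence locally free, sheaf. Its restriction to $C_x$ defines $\ord_\tau$.
\end{itemize}
For each $\tau$ there is an orthogonal basis for $\ord_\tau$ with orders $t_\tau/2$ and $-t_\tau/2$, where $t_\tau\in[0,1]$, and with wedge product of order $0$. We have $t_\tau=0$ at unmarked points. At a branch $b$ we call $t_b$ the \emph{angle} of the metric.

The \emph{degree} of the line spanned by $\tilde\sigma$ is $\sum_\tau\ord_\tau\tilde\sigma$. The degrees of two distinct lines have sum at most $0$. Let $\kappa_x$ be the maximum of $0$ and of the degrees of all lines in $\tilde E_x$, and put $\kappa=\sum_x\kappa_x$.

If $M$ is a line subbundle of $E$ and $S\subset\Gamma$ is a large enough finite set, then
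\begin{equation}\label{degree}
\deg M\leq\sum_{x\in S}\deg\tilde M_x .
\end{equation}
Indeed, let $\sigma$ be a rational section of $M$. At an unmarked point, $\ord_\tau\tilde\sigma$ is at least the degree of $\dv\sigma$ in the residue disc. The contributions of the two ends of a segment cancel.

\subsection{Two inequalities on the projective line}
For real numbers $t=(t_b)$ indexed by the branches at $x$, put
\[ \delta(t)=\min\Big\{\sum_b|t_b-n_b|\ \Big|\ n_b\in\ZZ,\ \sum_bn_b\text{ odd}\Big\}. \]
At a bivalent point $\delta\leq1$. At a vertex $\delta\leq1+\dist(t_b,\ZZ)$ for each $b$. For $t\in[0,1]^3$, the condition $\delta(t)>1$ means
\begin{equation}\label{triangle}
|t_1-t_2|<t_3<\min(t_1+t_2,\ 2-t_1-t_2).
\end{equation}

\begin{lemm}\label{rr}
Let $t$ be the angles at $x$. There are real numbers $o_\tau$, zero at unmarked points and with sum $(1-\delta(t))/2$, such that some $\tilde\sigma\neq0$ has $\ord_\tau\tilde\sigma\geq o_\tau$ for all $\tau$. In particular $\delta(t)\geq1-2\kappa_x$.
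\end{lemm}
\begin{proof}
Let $(n_b)$ realize $\delta(t)$. At $b$ there is an orthogonal basis with orders $t_b/2$ and $n_b-t_b/2$. Put $o_b=(n_b-|t_b-n_b|)/2$, the smaller of the two. The conditions $\ord_\tau\geq o_\tau$ define a vector bundle on $C_x$ of degree at least $-\sum n_b$. Now add the integer $(1-\sum n_b)/2$ to one $o_b$. The degree becomes at least $-1$, so there is a non-zero section.
\end{proof}

A family $(t_b)$ indexed by all branches of $\Gamma$ is \emph{interior} if $\dist(t_b,\ZZ)>2\varepsilon$ for all $b$ and $\delta(t)>1+2\varepsilon$ at every vertex.

\begin{lemm}\label{nonilp}
Let $(t_b)$ be interior and let $x\in\Gamma$. Let $(o_\tau)_{\tau\in C_x}$ be real numbers, almost all zero, with $\sum o_\tau\leq\varepsilon$. Suppose that $o_\tau\in\ZZ$ at unmarked points and that $\dist(2o_b,2\ZZ)=t_b$ at marked points. Then no rational $1$-form $\omega\neq0$ on $C_x$ satisfies $2o_\tau+\ord_\tau\omega\geq0$ for all $\tau$.
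\end{lemm}
\begin{proof}
Suppose that $\omega$ exists. If $x$ is bivalent, these non-negative numbers have sum at most $2\varepsilon$. This contradicts $\dist(t_b,\ZZ)>2\varepsilon$.

If $x$ is a vertex, their sum is at most $1+2\varepsilon$. Let $N\in\ZZ_{\geq0}$ be the contribution of the unmarked points, and put $n_b=-\ord_b\omega$. Then $N+\sum n_b$ is odd. Adding $N$ to one $n_b$ gives
\[ \delta(t)\leq N+\sum_b|2o_b-n_b|\leq1+2\varepsilon, \]
which is again a contradiction.
\end{proof}

\subsection{Integral connections}\label{integral}
A connection on a metrized bundle is \emph{integral} if $\|\nabla_\partial\sigma\|\leq\|\sigma\|$ everywhere on $\Gamma$. It then induces a connection on each $\tilde E_x$, regular at the unmarked points.

Subdivide $\Gamma$ so that each frame is a basis of $E$ on its open annulus. Multiply the $v_i$ by monomials so that $|\theta_i|\leq1/2$, and so that $\|v_1\|=\|v_2\|$ if $\theta_1\equiv\theta_2$ modulo $\ZZ$. The matrix $A$ of $\nabla_\partial$ has a Laurent expansion on the annulus. Let $\bar A$ be the reduction of its constant term, with the off-diagonal entries replaced by $0$ if $\theta_1\neq\theta_2$.

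By integrality, $A-\bar A$ has norm $<1$ inside the segment. The trace of $\bar A$ is the class of the integer $a=\theta_1+\theta_2$. So at any $K$-point $y$ of the open annulus we have, modulo the maximal ideal,
\begin{equation}\label{decouple}
\det A(y)\equiv\det\bar A,\qquad \det\psi(\partial)(y)\equiv\det(\bar A^p-\bar A)=\prod_{j\in\FF_p}\big(\det\bar A-j(a-j)\big).
\end{equation}

Suppose now that $h(E)=0$. Then the eigenvalues $\lambda_1,\lambda_2$ of $\bar A$ lie in $\FF_p$. When $\theta_1\neq\theta_2$ we number them as the diagonal entries. The number
\begin{equation}\label{exponent}
t'=\dist\big(2(\theta_i-\lambda_i)/p,\ 2\ZZ\big)\in[0,1]
\end{equation}
does not depend on $i$, nor on the integer chosen to represent $\lambda_i$. We call it the \emph{exponent} of $E$ on the branches of the segment.

Let $\tilde\sigma\in\tilde E_x$ be horizontal and non-zero, and put $o_\tau=\ord_\tau(\tilde\sigma)/p$. Its leading term at a marked point is killed by $\partial+\bar A$. Therefore
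\begin{equation}\label{horizontal}
o_\tau\in\ZZ\ \text{ at unmarked points},\qquad \dist(2o_b,2\ZZ)=t'_b\ \text{ at marked points}.
\end{equation}

\begin{lemm}\label{variation}
If $E$ is integral and $h(E)=0$, the exponent varies by at most $2\kappa/p$ along an edge.
\end{lemm}
\begin{proof}
Let $x$ be bivalent. The sections in Lemma \ref{rr} form a non-zero finite-dimensional space. It is stable under $\nabla$ along the vector field on $C_x$ that vanishes at the two marked points. An eigenvector spans a horizontal line whose degree lies in $[0,\kappa_x]$. The $p$-curvature of this line is nilpotent, hence zero, so the line has a horizontal generator. By \eqref{horizontal}, the two exponents at $x$ differ by at most $2\kappa_x/p$.
\end{proof}

\begin{lemm}\label{descent}
Let $E=F^*V$ be integral with $\psi=0$. The restriction of the norms to horizontal sections is a metric on $V$. Its angles are the exponents of $E$, and $\kappa(V)\leq\kappa(E)/p$.
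\end{lemm}
\begin{proof}
On a segment, $\mathrm{pr}=1-\nabla_\partial^{p-1}$ is a projector onto the horizontal sections, of norm at most $1$. Put $v_{ij}=\mathrm{pr}(z^jv_i)$ for $0\leq j<p$. Then $v_i=\sum_jz^{-j}v_{ij}$ and $\|v_{ij}\|\leq\|z^jv_i\|$. Expanding $v_1\wedge v_2$, we find at each point a pair $(j,j')$ with
\[ |v_{1j}\wedge v_{2j'}|=\|z^jv_1\|\,\|z^{j'}v_2\|\geq\|v_{1j}\|\,\|v_{2j'}\|. \]
Equality must then hold throughout. So the segment is a finite union of closed segments, on each of which one such pair is a frame of $V$.

The claim about angles is \eqref{horizontal}. The order of a section of $\tilde V_x$ computed in $\tilde E_x$ is at least $p$ times its order in $\tilde V_x$. This gives the last claim.
\end{proof}

\section{Proof of Theorem \ref{mumford}}\label{proofmumford}

\subsection{Good data}
We call a bundle \emph{good} if it has a metric with interior angles and $\kappa\leq\varepsilon$.

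\begin{lemm}\label{goodstable}
A good bundle $V$ is very stable. A connection on $V$ with $|h|\leq1$ on $\Gamma$ is integral.
\end{lemm}
\begin{proof}
Let $\phi\neq0$ be a nilpotent Higgs field, and let $x$ be a point where $\|\phi\|$ is maximal. Its reduction has the form $\tilde\sigma^2\otimes\omega$, and it has non-negative order at every point of $C_x$. This contradicts Lemma \ref{nonilp}, with $o_\tau=\ord_\tau\tilde\sigma$.

Now let $\nabla$ be a connection that is not integral. Suppose that the norm of $\nabla_\partial$ takes its maximum $|\lambda|>1$ at $x$, where $\lambda\in K$. The reduction of $\lambda^{-1}\nabla$ at $x$ is a non-zero Higgs field with non-negative order everywhere. By the same argument it is not nilpotent. Then \eqref{lead} gives $|h|_x=|\lambda|^{2p}>1$.
\end{proof}

The good Hodge data are, by definition, the good bundles and all unstable data.

Let $f=(L,\beta)$ be unstable and let $E\in W_f$. For a rational section $\sigma\neq0$ of $L$, declare $\sigma$ and $\nabla_\partial\sigma$ to be orthogonal, both of norm $|\sigma\wedge\nabla_\partial\sigma|^{1/2}$. This does not depend on $\sigma$ or on $z$, and it defines a metric on $E$.

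\begin{lemm}\label{goodunstable}
If $|h(E)|\leq1$ on $\Gamma$, then $E$ is integral for this metric and $\kappa\leq2g$.
\end{lemm}
\begin{proof}
In the frame $\sigma,\nabla_\partial\sigma$ we have $A=\left(\begin{smallmatrix}0&Q\\1&b\end{smallmatrix}\right)$. Here $b$ is a logarithmic derivative, so $|b|\leq1$. If $|Q|_x>1$, divide the second vector by a constant of size $|Q|_x^{1/2}$. Then \eqref{lead} gives $|h|_x=|Q|_x^p>1$. So $E$ is integral.

Put $w=\sigma\wedge\nabla\sigma$, so that $\dv w=2\dv\sigma+D$. At a marked point, $2\ord_b\tilde\sigma=\ord_b\tilde w$. At an unmarked point whose disc contains $n_\tau$ points of $D$,
\[ \ord_\tau\tilde w-n_\tau\leq2\ord_\tau\tilde\sigma\leq\ord_\tau\tilde w. \]
The second inequality holds because the reduced connection is regular at $\tau$.

Let $n_x=\sum_\tau n_\tau$. It follows that $\deg\tilde L_x\geq-n_x/2$. It also follows that $\deg\tilde L_x$ is at most $0$ at a bivalent point and at most $1/2$ at a vertex. Every other line has degree at most $-\deg\tilde L_x$. Hence $\kappa\leq g-1+n/2\leq2g$.
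\end{proof}

\subsection{Equidistribution of the exponents}
Let $f$ be good. By the last two lemmas, every zero of $f$ is integral for a metric with $\kappa\leq2g$. Number the edges from $1$ to $d$. For $j\in\FF_p$ put $t(j)=\dist(2j/p,2\ZZ)$.

\begin{prop}\label{equi}
The cycle of zeros of $f$ is a sum $\sum_{\mathbf j\in\FF_p^d}Z_{\mathbf j}$ of effective cycles of mass $p^{-d}$, with two properties.
\begin{enumerate}
\item On the edge $e$, all exponents of a point of $Z_{\mathbf j}$ are $t(j_e)+O(1/p)$.
\item Each zero occurs in at most $2^d$ of these cycles.
\end{enumerate}
\end{prop}
\begin{proof}
On each edge $e$ choose a segment with a frame normalized as in \ref{integral}, and a $K$-point $y_e$ of its open annulus. For stable $f$ the frame is fixed. For unstable $f$ it is $\sigma,\nabla_\partial\sigma$ with $\sigma$ fixed. In both cases the numbers $\theta_i$ and their sum $a_e$ do not depend on $E\in W_f$. The functions
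\[ u_e=\det A(y_e),\qquad h_e=\det\psi(\partial)(y_e) \]
are regular on $W_f$.

The quadratic differentials of norm at most $1$ on $\Gamma$ are the sections of the square of the dualizing sheaf of the stable model. Their reductions are identified with $k^d$ by the residues at the nodes. Hence the $h_e$ are coordinates of $h$, and $\sup_\Gamma|h|=\max_e|h_e|$.

Let $\mathbb{B}$ be the closed unit disc, and let $W^\circ=h^{-1}(\mathbb{B}^d)\subset W_f$. This is a smooth affinoid, and its points are integral connections. So $|u_e|\leq1$ on $W^\circ$. By \eqref{decouple}, the maps $h$ and $P(u)$ have the same reduction, where
\[ P(u)_e=\prod_{j\in\FF_p}\big(u_e-j(a_e-j)\big). \]

A morphism of affinoids is finite if and only if its reduction is finite \cite[6.3.5, Theorem 1]{BGR}. Since $h$ is finite, so are $u:W^\circ\to\mathbb{B}^d$ and the map
\[ W^\circ\times\mathbb{B}\to\mathbb{B}^d\times\mathbb{B},\qquad (E,s)\mapsto\big((1-s)h+sP(u),\ s\big). \]
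Both are flat, because source and target are smooth of the same dimension. Thus the zero scheme of $(1-s)h+sP(u)$ is finite and flat over $\mathbb{B}$. It is a disjoint union of pieces, indexed by the reduction of $u$.

Compare $s=0$ with $s=1$. The total degrees show that $u$ has degree $\gamma(f)$. The degrees of the pieces show that each $\mathbf j$ accounts for $\gamma(f)$ zeros of $h$, counted with multiplicity, at which $u_e\equiv j_e(a_e-j_e)$ for all $e$. Let $Z_{\mathbf j}$ be their cycle. At such a zero, the eigenvalues of $\bar A$ on the chosen segment are $j_e$ and $a_e-j_e$. This gives (2). Together with \eqref{exponent} and Lemma \ref{variation}, it gives (1).
\end{proof}

\subsection{The exponents determine the kind of the antecedent}
\begin{lemm}\label{kind}
Let $E$ be a zero of a good datum, with exponents $t'$.
\begin{enumerate}
\item If $t'$ is interior, then $E$ is clean and its antecedent is stable and good.
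\item If $\delta(t')<1-2\varepsilon$ at some vertex, then $\psi\neq0$.
\item If all exponents are at least $1-\frac1{6g}$, then $E$ is clean and its antecedent is maximal.
\end{enumerate}
\end{lemm}
\begin{proof}
If $\psi\neq0$, we can write $\psi=\sigma^2\otimes F^*\omega$. Here $\sigma$ is a horizontal rational section of $M=\ker\psi=F^*L'^{-1}$, and $\omega$ is a rational form on $X'$. At a point $x$, the numbers $o_\tau=\ord_\tau(\tilde\sigma)/p$ satisfy \eqref{horizontal}. Their sum is $\deg(\tilde M_x)/p\leq\varepsilon$.

(1) If $\psi\neq0$, take $x$ where $\|\psi\|$ is maximal. Then $2o_\tau+\ord_\tau\tilde\omega\geq0$ for all $\tau$, contrary to Lemma \ref{nonilp}. So $E=F^*V$. The bundle $V$ is good by Lemma \ref{descent}, and very stable by Lemma \ref{goodstable}.

(2) If $\psi=0$, then Lemmas \ref{descent} and \ref{rr} give $\delta(t')\geq1-2\varepsilon$.

(3) By (2) we have $\psi\neq0$. At a vertex, each of the three numbers $o_b$ is within $\frac1{12g}$ of $\frac12+\ZZ$. Hence $\deg(\tilde M_x)/p$ is within $\frac1{4g}$ of $\frac12+\ZZ$. It is at most $\varepsilon$, so it is at most $-\frac12+\frac1{4g}$. By \eqref{degree},
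\[ -\deg L'\leq(2g-2)\Big(-\frac12+\frac1{4g}\Big)+\varepsilon<-(g-2). \]
Thus $\deg L'=g-1$, and $\beta'$ has no zeros.
\end{proof}

\subsection{End of the proof}
Let $\Delta\subset[0,1]^d$ be the polytope where \eqref{triangle} holds at every vertex. Almost everywhere on $[0,1]^3$, the characteristic function of \eqref{triangle} equals
\[ \frac4\pi\sum_{n\geq1}\frac{\sin(\pi nt_1)\sin(\pi nt_2)\sin(\pi nt_3)}{n}. \]
This is a combination of four sawtooth series, so its partial sums are uniformly bounded. Multiply over the vertices and integrate. Since $\Gamma$ is connected, orthogonality forces the same $n$ at all vertices. Each edge contributes a factor $1/2$. Hence
\[ \mathrm{vol}(\Delta)=2^{-d}\sum_{n\geq1}\Big(\frac4{\pi n}\Big)^{2g-2}=\mu. \]

Consider the points $(t(j_e))_e$ for $\mathbf j\in\FF_p^d$, and take $C$ large. A proportion $\mu+O(1/p)$ of them have $\delta>1+C/p$ at every vertex. For these, the exponents on $Z_{\mathbf j}$ are interior, because $\delta\leq1+\dist(t_b,\ZZ)$. Lemma \ref{kind}(1) gives assertion (1) of the theorem.

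A proportion $1-\mu+O(1/p)$ have $\delta<1-C/p$ at some vertex. For these, $\psi\neq0$ on $Z_{\mathbf j}$. By Proposition \ref{equi}, each zero has mass at most $2^dp^{-d}$. So the zeros in Lemma \ref{bezout} have total mass $O(1/p)$. This gives (2).

A proportion $(7g)^{-d}+O(1/p)$ have all coordinates at least $1-\frac1{7g}$. Lemma \ref{kind}(3) applies to them and gives (3). \qed

\section{Proofs of Theorems \ref{special} and \ref{lift}}\label{proofrest}

\subsection{Proof of Theorem \ref{special}}
The Hodge data $f$ on the curves of $B$ form a Deligne--Mumford stack of finite type, and so do the pairs $(f,E)$ with $E\in W_f$. Cover both by finitely many bounded affine \'etale charts.

Let $(f,E)$ lie over $b\in B$, and let $f'$ lie over the Frobenius image of $b$. The statement that $E$ is a clean zero with antecedent $f'$ means the following.
\begin{itemize}
\item If $f'=V'$, there is a non-zero horizontal map $F^*V'\to E$.
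\item If $f'=(L',\beta')$, there is a non-zero horizontal map $F^*L'^{-1}\to E$, and $\psi$ is the product of $F^*\beta'$ with a nowhere vanishing section.
\end{itemize}
After shrinking $B$ once and for all, present the universal curve as a finite flat cover of $\mathbb{P}^1$. The conditions above concern sections whose poles have order $O(p)$. So they are rank conditions on matrices of size $O(p)$, with entries of degree $O(p)$ in the coordinates of the charts. They define a locally closed set, given by equations and inequations of degree $p^{O(1)}$.

Fix a word of length $\ell\leq R$ and a sequence of charts; there are $e^{O(R)}$ choices. The corresponding excursions form a locally closed subset $Z\subset B\times\mathbb{A}^{N}$, with $N=O(R)$. It is defined in degree $p^{O(R)}$, since the twist $X_j$ raises the coordinates of $b$ to the power $p^j$. By Proposition \ref{finite}, the fibres of $Z\to B$ are finite.

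Let $Z_1$ be a component of the closure of $Z$ in $B\times\mathbb{P}^N$ that dominates $B$. Then $\dim Z_1=\dim B$, and $Z_1-Z$ lies in a proper hypersurface section of $Z_1$ of degree $p^{O(R)}$. Let $\Sigma_R$ be the union of the images in $B$ of all these sections. It is a proper closed subset. By B\'ezout's inequality its total degree is $p^{O(R^2)}$.

Let $b\notin\Sigma_R$. Choose a valuation ring of the algebraic closure of $\FF_p(B)$ that is centred at $b$ and has residue field $\overline{\FF}_p$. By construction, each excursion of length at most $R$ on the generic curve extends over this ring. It reduces to an excursion on $X_b$ with the same word.

By Proposition \ref{finite} over the valuation ring, the mass of a zero in the special fibre is the sum of the masses of the generic zeros that reduce to it. By induction on the length, the generic chains that reduce to a given chain have total mass at most the mass of that chain. The theorem follows. \qed

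\subsection{Proof of Theorem \ref{lift}}
Let $k=\overline{\FF}_p$ and $W=W(k)$. We have $X_{j+m}=X_j$. A lift of $X$ to $W(\FF_q)$ gives lifts of all the $X_j$, which we use to define $F^*$ and $C^{-1}$. A line bundle of $2$-power order has a canonical lift with connection, denoted by the same letter.

For each word $w$ in the sum, choose a position carrying the letter $\lm$ and a maximal datum on the corresponding curve. To simplify notation, suppose that the position is $0$. The chains $(f_0,E_0,\dots,E_{m-1},f_m)$ with word $w$ have total mass $r_X(w)$. Since $\gamma(f_0)=\gamma(f_m)$, Lemma \ref{mult} gives
\begin{equation}\label{sumiota}
\sum_{\text{chains}}\ \prod_{j}\iota(E_j)\ \geq\ \sum_{\text{chains}}\ \prod_j\frac{\nu(E_j)}{\gamma(f_{j+1})}=q^d\,r_X(w).
\end{equation}
Fix a chain. There is a unique $\eta\in J[2]$ with $f_m=f_0\otimes\eta$. Put $E_m=E_0\otimes\eta$. We shall attach $|J(\FF_q)|\prod_j\iota(E_j)$ elements of $\cA(X)$ to the chain.

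\medskip\noindent\emph{Step 1: deformation spaces.}
For $1\leq j\leq m$, let $H_j$ be the Higgs bundle with $C^{-1}(H_j)=E_{j-1}$. Let $\cN_j\to\cF_j$ be the spaces attached to it in \ref{clean}. Let $\cM_j$ be the formal deformation space of $E_j$ over $W$. As $E_j$ is stable, $\cM_j$ is smooth of relative dimension $2d$. Twisting by $\eta$ identifies $\cM_0$ with $\cM_m$, and we read the indices of these spaces modulo $m$.

We construct the following objects:
\begin{itemize}
\item a smooth closed subspace $\cS_j\subseteq\cM_{j,k}$ of dimension $d+\dim\cF_j$, with a map to $\cF_j$ whose fibre is the completion of $W_{f_j}$ at $E_j$;
\item a smooth local formal $W$-scheme $\cG_j$ of relative dimension $2d$, with $\cG_{j,k}=\cS_j\times_{\cF_j}\cN_j$;
\item maps $\Psi_j:\cG_j\to\cM_j$ and $\Phi_j:\cG_j\to\cM_{j-1}$, which modulo $p$ are the projection to $\cS_j$, and the projection to $\cN_j$ followed by $C^{-1}$.
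\end{itemize}
If $f_j$ is stable, take $\cS_j=\cM_{j,k}$ and $\cG_j=\cM_j$, with $\Psi_j$ the identity and $\Phi_j=F^*$.

Suppose that $f_j=(L,\beta)$ is unstable. The locus in $\cM_j$ where the subbundle $L$ lifts is closed, because $H^0(L^{-2})=0$. It is defined by $h^1(L^{-2})=d-n$ equations. Let $\cS_j$ be its special fibre. It maps to $\cF_j$, and the fibre is the completed slice. So its tangent space has dimension at most $d+n$. Hence the locus is smooth over $W$, with normal bundle $H^1(L^{-2})$.

Choose coordinates $(a,b)$ on $\cM_j$ in which this locus is $a=0$, and substitute $a=p\xi$. Over $W[[b]]\langle\xi\rangle$ the universal connection $\cE$ contains $L$ modulo $p$. Let $\cH\subset\cE$ be the preimage of $L$. It is a vector bundle, stable under $p\nabla$, with determinant $p\cO$.

The Higgs bundle $\cH/p\cH$ is an extension of $L$ by $L^{-1}$ with Higgs field $\beta$. Its extension class is the obstruction to lifting $L$ modulo $p^2$, which is $\xi$ viewed as a normal vector. Let $\cG_j$ be the completion at the point where this Higgs bundle is $H_j$. Then $\cG_{j,k}=\cS_j\times_{\cF_j}\cN_j$. Let $\Psi_j$ be the map $a=p\xi$.

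The pull-backs of $\cH$ by local lifts $\phi$ of $F$ glue to a subsheaf $F^*\cH\subset F^*\cE$. It is stable under the connection, because $p$ divides $d\phi$. It defines $\Phi_j$. Modulo $p$, only the first two terms of Taylor's formula survive on $\cH$. So the reduction of $F^*\cH$ is $C^{-1}(\cH/p\cH)$, by \ref{cartier}.

In both cases $\Psi_j$ is injective and \'etale on generic fibres. After inverting $p$, the connection given by $\Phi_j$ is the Frobenius pull-back of the one given by $\Psi_j$.

\medskip\noindent\emph{Step 2: closing the orbit.}
Define $\cZ\subset\prod_{j\in\ZZ/m}\cG_j$ by the equations $\Phi_{j+1}=\Psi_j$. These are $2dm$ equations in $2dm$ variables. We compute the special fibre.

Let $Y_j=\cS_j\cap C^{-1}(\cN_{j+1})$. It is defined in $\cS_j$ by $d$ equations. Its fibre over the closed point of $\cF_j$ has finite length $\iota(E_j)$. So $Y_j$ is a complete intersection, finite and flat of degree $\iota(E_j)$ over $\cF_j$.

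A point of $\cZ_k$ is a family of points $y_j\in Y_j$ such that $y_j$ and $y_{j-1}$ have the same image in $\cF_j$. The space $\cF_m=\cF_0$ is a reduced point, because a maximal datum is rigid. So the condition at $j=0$ is empty, and we can choose $y_0,y_1,\dots,y_{m-1}$ in turn. Thus $\cZ_k$ is a tower of finite flat covers, of total length $\prod_j\iota(E_j)$. Consequently $\cZ$ is a complete intersection, finite and flat of this degree over $W$.

\medskip\noindent\emph{Step 3: the isocrystals.}
All the data descend to a finite subfield of $k$. So a point of the generic fibre of $\cZ$ gives connections $\cE_0,\dots,\cE_m=\cE_0\otimes\eta$ over the integers of a finite extension of $\mathbb{Q}_p$. They come with horizontal maps
\begin{equation}\label{ver}
\cE_{j-1}\longrightarrow F^*\cE_j
\end{equation}
that are isomorphisms after inverting $p$. Each $\cE_j[1/p]$ is irreducible. Indeed, a horizontal line subbundle in characteristic zero has degree zero, whereas $E_j$ is stable.

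The endomorphism $F^{m*}-1$ of $J$ is an isogeny. So there is a line bundle $\cL$ of $2$-power order with $F^{m*}(\cL\otimes\eta)\cong\cL$. Multiplying it by the fixed isocrystals of rank one, we get $|J(\FF_q)|$ isocrystals $\cL$ with this property. For each of them, $\cE_0[1/p]\otimes\cL$ is fixed by $F^{m*}$. By \ref{facts}(b) it gives an element $\Pi\in\cA(X)$.

The tangent space to the generic fibre of $\cZ$ at our point is the space of Frobenius invariants in $H^1(X,\ad\cE_0[1/p])$. It vanishes by \ref{facts}(c). So the generic fibre has exactly $\prod_j\iota(E_j)$ geometric points.

\medskip\noindent\emph{Step 4: the slope.}
If $f_j$ is stable, the map \eqref{ver} is an isomorphism. If $f_j=(L_j,\beta_j)$, its determinant is $p$. Its reduction then has kernel $F^*L_j^{-1}$ and image $F^*L_j$.

Compose these maps around the cycle. Modulo the maximal ideal, the image of one map of rank one has positive degree, and the kernel of the next has negative degree. So these two line subbundles meet only over a finite set.

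Let $x$ be a place of degree $r$ outside all these finite sets. Up to a twist and up to inversion, the Frobenius at $x$ is the product of the $mr$ fibres of the maps \eqref{ver} along the orbit of $x$. The reduction of this product has rank one and is not nilpotent, so the trace is a unit. The determinant has valuation $ir$, where $i$ is the number of unstable data in the cycle. So the eigenvalues have valuations $0$ and $ir$. Since $v(q_x)=mr$, we get $\slope(\Pi)=i/m$.

\medskip\noindent\emph{Step 5: the representations are distinct.}
Frobenius pull-back identifies the fixed isocrystals on the various $X_j$. On $X_j$, the element $\Pi$ corresponds to $\cE_j[1/p]\otimes\cL_j$, where $\cL_j=F^{(m-j)*}(\cL\otimes\eta)$.

Suppose that a second choice of word, chain, point and $\cL$ gives the same $\Pi$. Comparing determinants, we see that $\eta_j=\cL_j\otimes\cL_j'^{-1}$ has order at most two. Moreover $\cE_j'[1/p]\cong\cE_j[1/p]\otimes\eta_j$. Scale this isomorphism so that it is integral with non-zero reduction. By stability it is then an isomorphism $\cE'_j\cong\cE_j\otimes\eta_j$. Hence the two words are equal, and so are the two initial data $f_0$.

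Twisting acts freely on maximal data, so $\eta_0$ is trivial. Since $F^*\eta_{j+1}=\eta_j$, all the $\eta_j$ are trivial. Thus the chains, the points of $\cZ$ and the isocrystals $\cL$ coincide. Together with \eqref{sumiota}, this proves the theorem. \qed

\section{Some applications: the distribution and the existence of slopes}\label{appl}

\subsection{A lower bound for every slope}
Consider a random periodic word of period $m$. Its letters are independent, and equal $\ls,\lu,\lm$ with probabilities $\mu$, $1-\mu-\rho$ and $\rho$. Let $P_{m,R}(i)$ be the probability that a period has exactly $m-i$ letters $\ls$ and that any $R$ consecutive letters include $\lm$.

\begin{prop}\label{lower}
If $X/\FF_q$ is geometrically isomorphic to a curve of $B$ outside $\Sigma_R$, then
\[ \#\{\Pi\in\cA(X)\mid\slope(\Pi)=i/m\}\geq|J(\FF_q)|\;q^d\,(1-C/p)^m\,P_{m,R}(i). \]
\end{prop}
\begin{proof}
Take \'etale coordinates on the moduli stack of stable curves at a totally degenerate curve with smooth components. Send them to algebraically independent elements of $t\,\overline{\FF}_p[[t]]$. This gives a Mumford curve that is geometrically generic. So we may compute $r_{\rm gen}$ on it.

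Start at a maximal datum and choose successive zeros at random, according to their masses. By Theorem \ref{mumford}, at each good datum we can label the clean outcomes as follows, splitting masses where necessary:
\begin{itemize}
\item label $\ls$ for a mass $(1-C/p)\mu$ with good stable antecedent;
\item label $\lm$ for a mass $(1-C/p)\rho$ with maximal antecedent;
\item label $\lu$ for a further mass $(1-C/p)(1-\mu-\rho)$ with unstable antecedent, maximal or not.
\end{itemize}
We stop at an unlabelled outcome. We make these choices up to the first return to a maximal datum, and we repeat them after each return, transported by twisting.

A sequence of $m$ labels then has probability $(1-C/p)^m$ times its probability for independent letters. Take a periodic sequence of labels containing $\lm$, and read it starting just after a label $\lm$. Its probability is the total mass of the cyclic concatenations of labelled excursions that carry these labels.

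The label $\ls$ occurs exactly at the stable data. If any $R$ consecutive labels include $\lm$, all the excursions have length at most $R$. Forgetting the labels, we get
\[ \sum_w r_{\rm gen}(w)\geq(1-C/p)^mP_{m,R}(i), \]
where $w$ runs over the words with $m-i$ letters $\ls$ whose excursions have length at most $R$. Now apply Theorems \ref{special} and \ref{lift}.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
We may suppose that $m$ is large. Take $R=\lfloor c_1\sqrt m\rfloor$, with $c_1$ so small that $\Sigma_R$ has total degree at most $q^{1/2}$. Then $\Sigma_R$ contains a proportion $O(q^{-1/2})$ of $B(\FF_q)$. Let $X$ lie outside it.

By \ref{facts}(a) and Weil's bound for $|J(\FF_q)|$,
\[ |J(\FF_q)|\,q^d=\big(1+O(q^{-1/2})\big)\,\#\cA(X). \]
Let $b(i)=\binom mi(1-\mu)^i\mu^{m-i}$. Then $P_{m,R}(i)\leq b(i)$, and
\[ \sum_i\big(b(i)-P_{m,R}(i)\big)\leq m(1-\rho)^R=O(e^{-c\sqrt m}). \]
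By Proposition \ref{lower}, the proportion of $\Pi$ of slope $i/m$ is at least $(1-O(m/p))P_{m,R}(i)$. So the distribution of the slope and the binomial law are two probability measures that dominate a common measure of total mass $1-O(m/p+e^{-c\sqrt m})$. This proves the theorem. \qed

\subsection{Proofs of the corollaries}
Corollary \ref{clt} follows from Theorem \ref{Main} and the de Moivre--Laplace theorem. For its last assertion, suppose that $\slope(\Pi)>0$. For almost all $x$ the valuations of $\alpha_x$ and $\beta_x$ are opposite and non-zero. Hence $v(a_x)=\frac12(1-\slope(\Pi))\,v(q_x)$.

For Corollary \ref{exist}, let $U$ be the image of $B_{\FF_p}-\Sigma_R$. If $m/R\leq i\leq m$, we can place $i$ letters $\lm$ in a period, at distances at most $R$, and fill the other places with $\ls$. So $P_{m,R}(i)>0$, and Proposition \ref{lower} applies. \qed

\end{document}
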